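\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Cf}{Cf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\adj}{adj}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathbb I}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}

\title[Random matrix statistics for generic quantum graphs]
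{Random matrix statistics for generic quantum graphs\\ via random diagonal unitary matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Bohigas--Giannoni--Schmit conjecture for quantum graphs of growing
degree with generic vertex couplings. Take an $m$-regular expander with
incommensurate edge lengths of comparable size, and choose its vertex scattering
matrices once, according to the Haar measure. We show that the local statistics
of the resulting individual spectrum converge, as $m\to\infty$, to those of the
Gaussian Unitary Ensemble. The error bound does not depend on the number of
vertices, so the result covers complete graphs as well as graphs whose degree
grows arbitrarily slowly. The average over the energy is an integral over a
random diagonal unitary matrix, which we control by a character expansion,
with a moment bound from the graphical calculus of
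uniform block permutations. The second ingredient is an entropy inequality
showing that eigenvectors are equidistributed over the vertices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A central prediction of quantum chaos, due to Bohigas, Giannoni and Schmit
\cite{BGS}, is that the energy levels of a single chaotic system are locally
distributed like the eigenvalues of a large random matrix. Kottos and Smilansky
\cite{KS} proposed quantum graphs as the simplest setting in which to test it.
Here waves propagate along the edges of a network and are scattered by unitary
matrices at its vertices. If the edge lengths are incommensurate, averaging over
the energy amounts to attaching an independent uniform phase to each edge
\cite{BG,BW}. The conjecture then predicts random matrix statistics for large,
well connected graphs. Tanner \cite{Tanner} formulated it in terms of a
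spectral gap, and randomly chosen vertex couplings were considered in
\cite{KSch}. We refer to \cite{GS,BK} for surveys.

The evidence for the conjecture includes periodic orbit expansions \cite{BSW}
and supersymmetric derivations by Gnutzmann and Altland \cite{GA} and by
Pluha\v r and Weidenm\"uller \cite{PW}. These arguments rely on expansions
whose remainders are not rigorously controlled. The mathematical results known
to us address other questions. Star graphs with Kirchhoff conditions do not
have random matrix statistics \cite{BBK}. The theorem of Killip and Stoiciu
\cite{KSt} on CMV matrices gives such statistics for one-dimensional chains with
critically tuned reflection amplitudes. Quantum ergodicity is known on
expanding graphs for observables of macroscopic support \cite{BrW}. We are not
aware of a proof of random matrix statistics on the scale of the level spacing
for complete graphs, or for any other family of simple expanders.

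This paper supplies such a proof for generic couplings. The precise statement
is Theorem \ref{thm:main}, and the model is defined in Section
\ref{sec:graphs}.

\begin{theorem*}
Consider a sequence of $m$-regular graphs with $m\to\infty$ and spectral gaps
bounded away from zero. Give them rationally independent edge lengths with
bounded ratios, and draw the vertex scattering matrices independently from the
Haar measure. Then the law of the unfolded spectrum of the individual graph,
seen from a uniformly chosen high energy, converges in probability to the
sine process of the Gaussian Unitary Ensemble.
\end{theorem*}

No relation between the degree and the number of vertices is assumed. The
theorem concerns all couplings outside a set of small Haar measure. It does not
decide the conjecture for a prescribed coupling, for instance the Kirchhoff or
the Fourier one, nor in the presence of time reversal symmetry. At fixed degree
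it gives the sine process only up to an error that is small when the degree is
large.

One moment bound (Lemma \ref{lem:moment}) uses the graphical calculus of Nechita and Singh \cite{NS}.
It writes an integral over a random diagonal unitary matrix as a sum of
diagrams indexed by uniform block permutations, with weights obtained by
M\"obius inversion. The weights do not depend on the dimension, and the
diagrams carry no distinctness constraints. We combine the moment bound with a
character expansion and a gradient estimate to show
that the phases on the edges at \emph{one} vertex already reproduce the Haar
average over that vertex, for every smooth local spectral statistic
(Theorem \ref{thm:twirl}). This is what turns a statement about an ensemble
into a statement about an individual graph. Self-averaging of a similar kind
was obtained for Wigner matrices, by other methods, in \cite{CES}.

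It remains to show that one vertex sees the whole spectrum. The principle that
equidistribution of eigenvectors reduces local statistics to those of a single
block is the mean-field reduction of Bourgade, Erd\H os, Yau and Yin
\cite{BEYY}; in our setting it takes the simple form of Lemma
\ref{lem:compare}. For band matrices, equidistribution is derived from a
delicate analysis of resolvents \cite{BEYY,YY}. We prove it instead by
computing the entropy of the amplitude on an edge from each of its two
endpoints (Theorem \ref{thm:que}). Entropy has been used to study eigenvectors
of random regular graphs in \cite{BS}, through different inequalities.

Section \ref{sec:comb} recalls the graphical calculus and derives a moment
bound from it. Section \ref{sec:graphs} introduces quantum graphs. Sections
\ref{sec:twirl} and \ref{sec:que} contain the two main estimates, which are
combined in Section \ref{sec:main}. An anti-concentration lemma is proved in
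Appendix \ref{sec:app}.

\section{Combinatorial prerequisites}\label{sec:comb}

Throughout, $\mathcal U_m$ is the unitary group, $\I$ is an identity matrix,
and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. A \emph{random phase vector}
$z\in\C^m$ has independent coordinates, uniform on the unit circle.

\subsection*{Uniform block permutations}

A \emph{uniform block permutation} of $\{1,\dots,r\}$ consists of two
partitions of this set and a bijection between their blocks which preserves
sizes. We write $\mathcal{UBP}_r$ for the set of these objects. The number of
them with $\nu_j$ blocks of size $j$, for each $j$, is
\begin{equation}\label{eq:count}
\frac{r!^2}{\prod_j (j!)^{2\nu_j}\,\nu_j!}.
\end{equation}
Let $\mathcal D$ be a tensor network containing $r$ copies of $z$ and $r$
copies of $\bar z$. For $\pi\in\mathcal{UBP}_r$, form the diagram
$\mathcal D_\pi$ by erasing these copies and, for each matched pair of blocks,
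joining the corresponding legs into a single summation index.

\begin{theorem}[{\cite[Theorem 4.8 and Section 2]{NS}}]\label{thm:NS}
We have
\[
\E_z\mathcal D=\sum_{\pi\in\mathcal{UBP}_r}\Cf(\pi)\,\mathcal D_\pi .
\]
If $\pi$ has $\nu_j$ blocks of size $j$, then
$\Cf(\pi)=\prod_j\Cf(j)^{\nu_j}$, where
$\sum_{j\ge1}\Cf(j)x^j/j!^2=\log I_0(2\sqrt x)$ and $I_0$ is the modified
Bessel function.
\end{theorem}

\begin{lemma}\label{lem:weights}
For every $r$, $\sum_{\pi\in\mathcal{UBP}_r}|\Cf(\pi)|\le5\,r!^2$.
\end{lemma}

\begin{proof}
Let $2.40\ldots=t_1<t_2<\cdots$ be the positive zeros of the Bessel function
$J_0$. The product formula $I_0(2\sqrt x)=\prod_s(1+4x/t_s^2)$ shows that
$\Cf(j)$ has sign $(-1)^{j-1}$. Hence
$\sum_j|\Cf(j)|x^j/j!^2=-\log J_0(2\sqrt x)$ for $0\le x<t_1^2/4$. By
\eqref{eq:count} and multiplicativity,
\[
\sum_{r\ge0}\frac{x^r}{r!^2}\sum_{\pi\in\mathcal{UBP}_r}|\Cf(\pi)|
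=\frac1{J_0(2\sqrt x)}.
\]
Take $x=1$ and use $J_0(2)>1/5$.
\end{proof}

\begin{lemma}\label{lem:moment}
If $p$ is an $m\times m$ doubly stochastic matrix and $k\ge1$, then
\[
\E_z\Big|\sum_{i,j}p_{ij}z_iz_j\Big|^{2k}\le5\,(2k)!^2\,m^k .
\]
\end{lemma}

\begin{proof}
The network has $k$ boxes $p$ attached to two copies of $z$ each, and $k$
boxes $p$ attached to two copies of $\bar z$ each. View $\mathcal D_\pi$ as a
multigraph whose vertices are the summation indices and whose edges are the
boxes. Every vertex meets one of the first $k$ boxes, so there are at most $k$
connected components. In each component keep a spanning tree, bound the other
edges by $1$, and sum over the leaves successively. This gives
$0\le\mathcal D_\pi\le m^k$. Now apply Theorem \ref{thm:NS} and Lemma
\ref{lem:weights} with $r=2k$.
\end{proof}

\begin{example}
For $k=1$ there are three diagrams, with weights $1,1,-1$, and the expectation
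equals $\sum_{i,j}p_{ij}^2+\sum_{i,j}p_{ij}p_{ji}-\sum_ip_{ii}^2\le2m$.
\end{example}

\subsection*{Representations of the unitary group}

The irreducible representations $\rho_\lambda$ of $\mathcal U_m$ are indexed by
integer sequences $\lambda_1\ge\dots\ge\lambda_m$, see \cite{FH}. Write
$\chi_\lambda$ for the character and $d_\lambda$ for the dimension. We give the
Hermitian matrices the inner product $\Tr(HH')$. The matrix coefficients of
$\rho_\lambda$ are then eigenfunctions of the positive Laplacian of
$\mathcal U_m$, with eigenvalue
\[
\kappa_\lambda=\sum_i\lambda_i^2+\sum_{i<j}(\lambda_i-\lambda_j).
\]
We say that $\lambda$ has \emph{level} $k$ if $\sum_i\lambda_i=0$ and
$\sum_i|\lambda_i|=2k$. In that case $\rho_\lambda$ occurs in
$(\C^m)^{\otimes k}\otimes(\overline{\C^m})^{\otimes k}$, whose character is
$|\Tr(\cdot)|^{2k}$.

\begin{lemma}\label{lem:reps}
If $\lambda$ has level $k$, then $\kappa_\lambda\ge mk$. If moreover $4k\le m$,
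then $d_\lambda\ge(m/2)^{2k}/k!^2$.
\end{lemma}

\begin{proof}
First, $\kappa_\lambda\ge\frac12\sum_i|\sum_j(\lambda_i-\lambda_j)|=mk$. Next,
$\lambda_1+\dots+\lambda_j\ge\min(j,k,m-j)$ for all $j$, as one sees by
separating the cases $\lambda_j\ge1$, $\lambda_{j+1}\le-1$ and
$\lambda_j=\lambda_{j+1}=0$. So $\lambda$ dominates the vector with $k$ entries
$1$, then $m-2k$ entries $0$, then $k$ entries $-1$. All
$m!/(k!^2(m-2k)!)$ rearrangements of this vector are therefore weights of
$\rho_\lambda$.
\end{proof}

\section{Quantum graphs and their spectra}\label{sec:graphs}

\subsection*{The model}

Let $\mathcal G$ be a connected $m$-regular graph on $n$ vertices, with
$m\ge2$. Parallel edges are allowed and loops are not. Its \emph{spectral gap}
$\gamma\in(0,2]$ is one minus the second largest eigenvalue of the adjacency
matrix divided by $m$. Each edge gives two directed \emph{bonds} $b$ and
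$\bar b$, so there are $N=mn$ bonds. We denote the standard basis of $\C^N$ by
$(e_b)$.

Let $\Out(v)$ and $\In(v)$ be the sets of bonds leaving and entering a vertex
$v$, and let $\Pi_v$ be the coordinate projection onto $\Out(v)$. For
$\psi\in\C^N$, write $\psi_v$ and $\psi^v$ for the restrictions of $\psi$ to
$\Out(v)$ and $\In(v)$. Both are regarded as elements of $\C^m$, indexed by
the edges at $v$.

\begin{definition}
A \emph{quantum graph} on $\mathcal G$ is given by lengths
$\ell_b=\ell_{\bar b}>0$ and vertex scattering matrices $W_v\in\mathcal U_m$.
Put $L=\operatorname{diag}(\ell_b)$ and define $S\in\mathcal U_N$ by
$(S\psi)_v=W_v\psi^v$. The \emph{spectrum} $(k_j)$ consists of the real
numbers $k$ with $\det(\I-e^{\ii kL}S)=0$, counted with multiplicity.
\end{definition}

This is the usual scattering description of a quantum graph \cite{GS,BK}. The
$k_j$ are the eigenvalues of the self-adjoint operator $-\ii\,\mathrm d/\mathrm dx$
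on $\bigoplus_bL^2(0,\ell_b)$, with the boundary condition that the vector of
initial values is $S$ times the vector of terminal values. Their mean density
is $\Tr L/2\pi$. We assume that the lengths of the $N/2$ edges are linearly
independent over $\mathbb Q$, and we set $\Lambda=N\max_b\ell_b/\Tr L\ge1$.

In what follows $f$ is a smooth, compactly supported real function on
$\mathbb R$. The local statistics of the spectrum are encoded by the
characteristic functional
\begin{equation}\label{eq:PhiS}
\Phi_S(f)=\lim_{K\to\infty}\frac1K\int_0^K
\exp\Big(\ii\sum_jf\Big(\frac{\Tr L}{2\pi}(k_j-k)\Big)\Big)\dd k .
\end{equation}
This quantity involves no randomness: it is attached to one operator.

\subsection*{Counting measures}

Let $U$ be unitary, and let $Y$ be a non-negative diagonal matrix of the same
size with $\Tr Y=1$. Assume that $Y$ is invertible or that $1$ is not an
eigenvalue of $U$. Define
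\[
\Xi_Y(U)=\sum_{x\in\mathbb R}\dim\ker(\I-e^{2\pi\ii xY}U)\,\delta_x .
\]
For $M\in\mathcal U_m$, the measure $\Xi_{\I/m}(M)$ is the periodic set of
eigenphases of $M$, reflected and rescaled to unit density. We put
\begin{equation}\label{eq:F}
F(M)=\exp\big(\ii\langle\Xi_{\I/m}(M),f\rangle\big),\qquad
\Phi_m^{\rm CUE}(f)=\int_{\mathcal U_m}F(M)\dd M .
\end{equation}
It is classical that $\Phi_m^{\rm CUE}(f)$ converges, as $m\to\infty$, to the
characteristic functional of the determinantal process with kernel
$\sin\pi(x-y)/\pi(x-y)$ \cite{Meckes}. This is the \emph{sine process}, the
bulk limit of the Gaussian Unitary Ensemble.

We shall use Rellich's theorem \cite{Kato}: for Hermitian $H$, the matrix
$e^{\ii tH}U$ has an orthonormal eigenbasis $\psi_a(t)$ and real eigenphases
$\theta_a(t)$ that are analytic in $t$, and
$\theta_a'=\langle\psi_a,H\psi_a\rangle$. Let $\sigma(U)$ be the sum of the
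fractional parts of the numbers $\theta_a/2\pi$. For $H=2\pi Y$ the
eigenphases are non-decreasing, and none of them is a constant in
$2\pi\mathbb Z$. So $\Xi_Y(U)$ is the derivative of
$\sum_a\lfloor\theta_a(x)/2\pi\rfloor=x-\sigma(e^{2\pi\ii xY}U)+\text{const}$,
and
\begin{equation}\label{eq:counting}
\langle\Xi_Y(U),f\rangle=\int f(x)\dd x+\int f'(x)\,\sigma(e^{2\pi\ii xY}U)\dd x .
\end{equation}

The next lemma is the familiar passage from energies to phases \cite{BG,BW}.

\begin{lemma}\label{lem:energy}
Let $D$ be the diagonal unitary matrix carrying one independent uniform phase
for each edge, the same on $b$ and on $\bar b$. With $Y=L/\Tr L$, the limit
\eqref{eq:PhiS} exists and
$\Phi_S(f)=\E_D\exp(\ii\langle\Xi_Y(DS),f\rangle)$.
\end{lemma}

\begin{proof}
The sum in \eqref{eq:PhiS} is $\langle\Xi_Y(e^{\ii kL}S),f\rangle$. The
function $\sigma$ is bounded, and it is continuous at matrices without the
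eigenvalue $1$. Hence \eqref{eq:counting} is continuous in $U$. By the
Kronecker--Weyl theorem, $e^{\ii kL}$ equidistributes to the law of $D$.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $U$ be a random unitary matrix whose law is invariant under left
multiplication by diagonal unitaries. Suppose that its spectrum is almost
surely simple, with unit eigenvectors $\psi_a$. For non-negative diagonal
$Y,Y'$ of trace one,
\[
\E\big|\langle\Xi_Y(U)-\Xi_{Y'}(U),f\rangle\big|
\le\Big(\int|xf'(x)|\dd x\Big)\;
\E\sum_a\big|\langle\psi_a,(Y-Y')\psi_a\rangle\big| .
\]
\end{lemma}

\begin{proof}
By invariance, $1$ is almost surely not an eigenvalue of $U$. Fix $x$ and let
$\theta_a(t)$ be the analytic eigenphases of
$U_t=e^{2\pi\ii x(Y'+t(Y-Y'))}U$. Their sum is constant since
$\Tr(Y-Y')=0$. Therefore
\[
|\sigma(U_1)-\sigma(U_0)|\le\sum_a
\Big|\Big\lfloor\frac{\theta_a(1)}{2\pi}\Big\rfloor
-\Big\lfloor\frac{\theta_a(0)}{2\pi}\Big\rfloor\Big| .
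\]
Multiplying $U$ by an independent uniform phase preserves its law, and the
average of the right-hand side over this phase is
$\sum_a|\theta_a(1)-\theta_a(0)|/2\pi$. This is at most
$|x|\int_0^1\sum_a|\langle\psi_a(t),(Y-Y')\psi_a(t)\rangle|\dd t$. Each $U_t$
has the law of $U$, so the claim follows from \eqref{eq:counting}.
\end{proof}

\subsection*{Scattering solutions}

From now on the $W_v$ are independent and Haar distributed. The law of $S$ is
then invariant under left multiplication by diagonal unitaries.

\begin{lemma}\label{lem:simple}
Almost surely, $S$ has simple spectrum and no eigenvector of $S$ has a zero
coordinate.
\end{lemma}

\begin{proof}
It suffices that $\det(e_b,Se_b,\dots,S^{N-1}e_b)\ne0$ for each $b$. This
determinant is an analytic function on the connected group $\mathcal U_m^n$, so
we need only one point where it does not vanish. There is a closed walk using
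every bond exactly once. Choosing the $W_v$ to be the permutation matrices that
follow this walk makes $S$ a cyclic permutation of the bonds.
\end{proof}

Let $\mathcal K$ be a non-empty set of vertices and put
$P=\sum_{w\notin\mathcal K}\Pi_w$. The matrix $PS$ depends only on
$(W_w)_{w\notin\mathcal K}$. Its law is invariant under multiplication by a
phase, so $\I-PS$ is almost surely invertible. Given a vector $\xi$ supported
on the bonds leaving $\mathcal K$, the \emph{scattering solution}
$\psi=(\I-PS)^{-1}\xi$ is the unique vector which agrees with $\xi$ on those
bonds and satisfies $\psi_w=W_w\psi^w$ for all $w\notin\mathcal K$. Since
$\sum_w\|\psi_w\|^2=\sum_w\|\psi^w\|^2$, the map sending $\xi$ to the
restriction of $\psi$ to the bonds entering $\mathcal K$ is unitary.

For $\mathcal K=\{u\}$ we write $\psi=\Psi_u\xi$ and $\psi^u=\Theta_u\xi$. Thus
$\Theta_u\in\mathcal U_m$, and neither $\Psi_u$ nor $\Theta_u$ depends on
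$W_u$. The equation $e^{\ii\phi\Pi_u}S\psi=\psi$ is equivalent to
$\psi=\Psi_u\psi_u$ together with $e^{\ii\phi}W_u\Theta_u\psi_u=\psi_u$. In
particular,
\begin{equation}\label{eq:reduce}
\Xi_{\Pi_u/m}(S)=\Xi_{\I/m}(W_u\Theta_u).
\end{equation}

\section{Diagonal twirling of spectral statistics}\label{sec:twirl}

The phases on the edges at a vertex act on both sides of its scattering matrix.
We show that, for most scattering matrices, integrating over these $m$ phases
has the same effect on $F$ as integrating over all of $\mathcal U_m$.

\begin{theorem}\label{thm:twirl}
Fix $\Theta\in\mathcal U_m$, let $Z=\operatorname{diag}(z)$ for a random phase
vector $z$, and define $g(W)=\E_zF(ZWZ\Theta)$, with $F$ as in \eqref{eq:F}.
Then
\[
\int_{\mathcal U_m}\big|g(W)-\Phi_m^{\rm CUE}(f)\big|^2\dd W
\le\frac{320}m+\frac{\|f'\|_{L^1}^2}{m^{1/6}} .
\]
\end{theorem}

\begin{proof}
Expand the class function $F$ as $\sum_\lambda\widehat F(\lambda)\chi_\lambda$,
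where $\sum_\lambda|\widehat F(\lambda)|^2=1$. Then $g$ is the orthogonal sum of
the functions
\[
g_\lambda(W)=\widehat F(\lambda)\Tr(\rho_\lambda(W)G_\lambda),\qquad
G_\lambda=\E_z\rho_\lambda(Z\Theta Z).
\]
Multiplying $z$ by a phase shows that $G_\lambda=0$ unless
$\sum_i\lambda_i=0$. The term of level zero is the constant
$\Phi_m^{\rm CUE}(f)$. We split the other terms at the level $K=m^{1/6}/4$.

\smallskip\noindent\emph{Low levels.}
By Schur orthogonality,
$\|g_\lambda\|_{L^2}^2=|\widehat F(\lambda)|^2\|G_\lambda\|_2^2/d_\lambda$. The
quotient of two independent copies of $Z$ has the law of $Z$, so
$\|G_\lambda\|_2^2=\E_z\chi_\lambda(\Theta^*Z\Theta Z)$. In particular this
expectation is non-negative for every irreducible character. For $\lambda$ of
level $k$ it follows that
\[
\|G_\lambda\|_2^2\le\E_z|\Tr(\Theta^*Z\Theta Z)|^{2k}
=\E_z\Big|\sum_{i,j}|\Theta_{ij}|^2z_iz_j\Big|^{2k}\le5\,(2k)!^2m^k,
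\]
by Lemma \ref{lem:moment}. If $1\le k\le K$, Lemma \ref{lem:reps} gives
\[
\frac{\|G_\lambda\|_2^2}{d_\lambda}\le5\Big(\frac{64k^6}m\Big)^k
\le5\cdot\frac{64k^6}m\cdot64^{-(k-1)}\le\frac{320}m .
\]
These levels therefore contribute at most $320/m$.

\smallskip\noindent\emph{High levels.}
We have $F(M)=\exp(\ii\Tr h(M))$, where
$h(e^{\ii\theta})=\sum_{j\in\mathbb Z}f(jm-m\theta/2\pi)$. The derivative $h'$
with respect to $\theta$ satisfies $\int_0^{2\pi}|h'|\le\|f'\|_{L^1}$. Let $H$
be Hermitian and put $M=ZWZ\Theta$. Replacing $W$ by $e^{\ii tH}W$ replaces $M$
by $e^{\ii tZHZ^*}M$. The derivative of $g$ at $t=0$ is thus bounded in modulus
by
\[
\E_z\big|\Tr(h'(M)ZHZ^*)\big|\le\E_z\Tr\big(|h'|(M)\,Z|H|Z^*\big).
\]
Multiplying $z$ by a uniform phase rotates $M$ uniformly and leaves $Z|H|Z^*$
fixed. The last expression is therefore at most
$\|f'\|_{L^1}\Tr|H|/2\pi\le\|f'\|_{L^1}\sqrt m\,\|H\|_2/2\pi$. Applying this to
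the real and imaginary parts of $g$, and using Lemma \ref{lem:reps}, we get
\[
mK\sum_{\lambda\text{ of level}>K}\|g_\lambda\|_{L^2}^2
\le\sum_\lambda\kappa_\lambda\|g_\lambda\|_{L^2}^2
=\int\|\nabla g\|^2\dd W\le\frac{m\|f'\|_{L^1}^2}{2\pi^2}.
\]
These levels contribute at most $\|f'\|_{L^1}^2m^{-1/6}$.
\end{proof}

\section{Equidistribution of eigenvectors}\label{sec:que}

We first describe a typical eigenvector.

\begin{definition}
Draw $S$, choose one of its $N$ eigenvalues $e^{\ii\theta}$ uniformly, and let
$\psi$ be a corresponding unit eigenvector with a uniform global phase. Then
replace every $W_v$ by $e^{-\ii\theta}W_v$, so that $S\psi=\psi$. We denote the
joint law of $((W_v)_v,\psi)$ by $\Prob^\circ$. The \emph{normalized mass} at a
vertex $v$ is
\[
X_v=n\|\psi_v\|^2=n\|\psi^v\|^2 .
\]
\end{definition}

The $X_v$ are almost surely positive, and their average over the vertices is
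$1$. Our aim is to show that most of them are close to $1$. It is useful to
weight $\Prob^\circ$ by the mass at one vertex, so we set
$\Prob^u=X_u\Prob^\circ$ and write $\E^u$ for the corresponding integral. The
following lemma is a form of spectral averaging.

\begin{lemma}\label{lem:vertex}
The measure $\Prob^u$ is a probability. Under it, the matrices $(W_w)_{w\ne u}$
are independent and Haar distributed, and $\psi=\Psi_u\psi_u$. Each of the two
vectors $\psi_u/\|\psi_u\|$ and $\psi^u/\|\psi^u\|$ is uniform on the unit
sphere of $\C^m$ and independent of $(W_w)_{w\ne u}$.
\end{lemma}

\begin{proof}
Let $h\ge0$ be a function of $\mathbf W=(W_w)_{w\ne u}$ and of a line in
$\C^m$. The matrix $S_\phi=e^{\ii\phi\Pi_u}S$ has the law of $S$, and its
eigenphases satisfy $\theta_a'(\phi)=\|(\psi_a)_u\|^2$. Hence
\[
\E^\circ[X_uh]=\frac1m\,\E\int_0^{2\pi}\sum_a\theta_a'(\phi)\,
h\big(e^{-\ii\theta_a}\mathbf W,\C(\psi_a)_u\big)\frac{\mathrm d\phi}{2\pi}.
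\]
Change variables from $\phi$ to $\theta$ along each branch. The integral
becomes the average, over $\theta\in[0,2\pi)$, of
$\sum h(e^{-\ii\theta}\mathbf W,\C\psi_u)$. Here the sum runs over the pairs
$(\phi,\C\psi)$ with $\phi\in[0,2\pi)$ and $S_\phi\psi=e^{\ii\theta}\psi$.

Fix $\theta$ and form $\Psi_u,\Theta_u$ from the Haar distributed family
$e^{-\ii\theta}\mathbf W$. The last equation says that $\psi=\Psi_u\psi_u$ and
$e^{\ii(\phi-\theta)}W_u\Theta_u\psi_u=\psi_u$. So the lines $\C\psi_u$ in the
sum are the $m$ eigenlines of $W_u\Theta_u$. Given $\mathbf W$, this matrix is
Haar distributed, and a uniformly chosen eigenline is uniformly distributed.
This proves the claims about $\psi_u$. The claim about $\psi^u$ follows since
$\psi^u=\Theta_u\psi_u$.
\end{proof}

Fix now a bond $b$ from $u$ to $v$, and let $\mathcal F$ be the
$\sigma$-algebra generated by $(W_w)_{w\ne u,v}$. Define the $m\times m$ matrix
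$R$ by $R\xi=(\Psi_u\xi)_v$, and put
\[
\delta_b=\frac{\|Re_b\|^2}{\|R\|_2^2}\in[0,1].
\]
This number measures how much the amplitude on the single bond $b$ influences
the mass at $v$. We also introduce
\[
\Gamma_u=\frac{m|\psi(b)|^2}{\|\psi_u\|^2},\qquad
\Gamma_v=\frac{m|\psi(b)|^2}{\|\psi^v\|^2},\qquad
r=\frac{X_v}{X_u}=\frac{\Gamma_u}{\Gamma_v}.
\]
Since $X_u\Gamma_u=X_v\Gamma_v$, we have the change of measure
\begin{equation}\label{eq:flow}
\Gamma_u\Prob^u=\Gamma_v\Prob^v .
\end{equation}
By Lemma \ref{lem:vertex}, the law of $\Gamma_u$ under $\Prob^u$ is the law of
$\Gamma_v$ under $\Prob^v$. It has mean $1$ and second moment $2m/(m+1)$, and in
both cases the variable is independent of $\mathcal F$.

Under $\Prob^u$ we may write $\psi_u/\|\psi_u\|=\xi/\|\xi\|$, where $\xi$ is a
standard complex Gaussian vector independent of $(W_w)_{w\ne u}$. Then
$r=\|R\xi\|^2/\|\xi\|^2$. We write $\E_\xi$ for the integral over $\xi$ alone.

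\begin{lemma}\label{lem:entropy}
For every event $\mathcal E\in\mathcal F$,
\[
\E^\circ\big[(\sqrt{X_u}-\sqrt{X_v})^2;\mathcal E\big]
\le\E^u\big[\sqrt{\delta_b};\mathcal E\big].
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:vertex}, $\Prob^u(\mathcal E)=\Prob^v(\mathcal E)$. The
left-hand side is therefore
\begin{equation}\label{eq:hellinger}
2\,\E^u[1-\sqrt r;\mathcal E]\le-\E^u[\E_\xi\log r;\mathcal E].
\end{equation}
On the other hand, \eqref{eq:flow} and the equality of laws above give
\begin{equation}\label{eq:entropy}
\E^u[\Gamma_u\log r;\mathcal E]
=\E^u[\Gamma_u\log\Gamma_u;\mathcal E]-\E^v[\Gamma_v\log\Gamma_v;\mathcal E]=0 .
\end{equation}
It remains to show that the factor $\Gamma_u$ has little effect. The norm of
$\xi$ is independent of its direction, so
\[
\E_\xi[(\Gamma_u-1)\log r]=\E_\xi[(|\xi_b|^2-1)\log r]=c(R^*R)-c(\I),
\]
where $c(M)=\E_\xi[(|\xi_b|^2-1)\log\langle\xi,M\xi\rangle]$. Inserting
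$\log y=\int_0^\infty(e^{-s}-e^{-sy})\dd s/s$ and computing the Gaussian
integrals, we find, for non-zero positive semi-definite $M$,
\[
c(M)=\int_0^\infty\frac{\langle e_b,M(\I+sM)^{-1}e_b\rangle}{\det(\I+sM)}\dd s\ge0 .
\]
Put $\mu=\langle e_b,Me_b\rangle$ and $\tau=\Tr M$. The numerator is at most
$\mu/(1+s\mu)$ by concavity, and the denominator is at least $1+s\tau$. Since
$(1+s\mu)(1+s\tau)\ge(1+s\sqrt{\mu\tau})^2$, we obtain
$c(M)\le\sqrt{\mu/\tau}$. Consequently
\[
-1\le\E_\xi[(\Gamma_u-1)\log r]\le\sqrt{\delta_b}.
\]
Integrate this over $\mathcal E$ and use \eqref{eq:entropy} to bound the
right-hand side of \eqref{eq:hellinger}.
\end{proof}

We next bound $\delta_b$. We do so only on an event which, for every edge,
holds for at least one of its two orientations. Write the scattering solution
for $\mathcal K=\{u,v\}$ with data $\xi$ on $\Out(u)$ and $\eta$ on $\Out(v)$ as
$A\xi+B\eta$. The non-zero matrices $A$ and $B$ are $\mathcal F$-measurable, and
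by uniqueness
\begin{equation}\label{eq:ABR}
\Psi_u=A+BR .
\end{equation}
Let $\mathcal E_b=\{\|A\|_2\le\|B\|_2\}\in\mathcal F$. Reversing $b$ exchanges
$A$ and $B$, so $\mathcal E_b\cup\mathcal E_{\bar b}$ is the whole space.
Finally, put
\[
J_b=\frac{\|\Psi_ue_b\|^2}{\|\Psi_u\|_2^2},\qquad\text{so that}\qquad
\sum_{b\in\Out(u)}J_b=1 .
\]

\begin{lemma}\label{lem:influence}
We have $\E^u[\sqrt{\delta_b};\mathcal E_b]\le4\,(\E^uJ_b)^{1/5}$.
\end{lemma}

\begin{proof}
Let $x=Re_b$. The bond $b$ ends at $v$, so $Ae_b=e_b$ and
$\Psi_ue_b=e_b+Bx$. The vector $Bx$ vanishes on $\Out(u)$, whence
$\|Bx\|\le\|\Psi_ue_b\|$. Therefore $\delta_b\le J_bT_1T_2T_3$, where
\[
T_1=\frac{\|B\|_2^2\,\|x\|^2}{m\|Bx\|^2},\qquad
T_2=\frac{\|\Psi_u\|_2^2}{\|B\|_2^2},\qquad
T_3=\frac m{\|R\|_2^2}.
\]
We estimate the three factors in turn.

The equation at $v$ reads $x=W_v(e_b+Cx)$, where $C\eta=(B\eta)^v$. The matrix
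$C$ is a block of a unitary matrix, so it is a contraction. Under $\Prob^u$, the
matrix $W_v$ is Haar distributed and independent of $(B,C)$. Lemma
\ref{lem:anti} gives $\E^u\sqrt{T_1}\le8$.

For $T_2$, note that $\psi_v=R\psi_u$. Applying Lemma \ref{lem:vertex} at $u$
and then at $v$, we obtain
\[
\E^u\frac{\|BR\|_2^2}{\|B\|_2^2}
=m\,\E^u\frac{\|B\psi_v\|^2}{\|B\|_2^2\,\|\psi_u\|^2}
=m\,\E^v\frac{\|B\psi_v\|^2}{\|B\|_2^2\,\|\psi_v\|^2}=1 .
\]
On $\mathcal E_b$, \eqref{eq:ABR} gives
$\|\Psi_u\|_2^2\le2\|B\|_2^2+2\|BR\|_2^2$. Hence $\E^u[T_2;\mathcal E_b]\le4$.

Lastly, $T_3=1/\E_\xi r$. By the Cauchy--Schwarz inequality,
$1=(\E_\xi\Gamma_u)^2\le\E_\xi[r]\,\E_\xi[\Gamma_u^2/r]$, that is,
$T_3\le\E_\xi[\Gamma_u\Gamma_v]$. Then \eqref{eq:flow} yields
$\E^uT_3\le\E^v\Gamma_v^2\le2$.

Since $\sqrt{\delta_b}\le\delta_b^{1/5}$, H\"older's inequality with exponents
$5,\frac52,5,5$ bounds $\E^u[\sqrt{\delta_b};\mathcal E_b]$ by
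$(8^2\cdot4\cdot2\cdot\E^uJ_b)^{1/5}\le4(\E^uJ_b)^{1/5}$.
\end{proof}

The two lemmas compare the masses at adjacent vertices. The spectral gap turns
this into a global statement.

\begin{theorem}\label{thm:que}
For every connected $m$-regular graph with spectral gap $\gamma$,
\[
\frac1n\sum_v\E^\circ|X_v-1|\le6\,\gamma^{-1/2}m^{-1/10}.
\]
\end{theorem}

\begin{proof}
For a bond $b$ from $u$ to $v$, apply Lemmas \ref{lem:entropy} and
\ref{lem:influence} to $(b,\mathcal E_b)$ and to
$(\bar b,\mathcal E_{\bar b})$. This gives
\[
\E^\circ(\sqrt{X_u}-\sqrt{X_v})^2
\le4(\E^uJ_b)^{1/5}+4(\E^vJ_{\bar b})^{1/5}.
\]
The $J_b$ leaving a vertex sum to $1$. By concavity, the average of the
right-hand side over all bonds is at most $8m^{-1/5}$.

Let $s=\frac1n\sum_v\sqrt{X_v}\in[0,1]$. The variance of $\sqrt{X_v}$ over the
vertices is $1-s^2$. By the definition of $\gamma$, the average of
$(\sqrt{X_u}-\sqrt{X_v})^2$ over the bonds is at least
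$2\gamma(1-s^2)\ge2\gamma(1-s)$. Thus
\[
\E^\circ\frac1n\sum_v(\sqrt{X_v}-1)^2=2\,\E^\circ(1-s)\le8\gamma^{-1}m^{-1/5}.
\]
The claim follows from the Cauchy--Schwarz inequality, because
$\frac1n\sum_v(\sqrt{X_v}+1)^2\le4$.
\end{proof}

\begin{remark}
The observable in Theorem \ref{thm:que} is supported on the $m$ bonds at a single
vertex, and the bound is uniform in $n$. For a sufficiently large \emph{fixed}
degree, it already shows that typical eigenvectors are spread over most of the
vertices of any expander.
\end{remark}

\section{Spectral statistics of generic quantum graphs}\label{sec:main}

We can now compare the spectrum of an individual graph with that of a random
matrix. The expectation below is taken outside the absolute value, and only
over the choice of the couplings.

\begin{theorem}\label{thm:main}
Let $\mathcal G$ be a connected $m$-regular graph with spectral gap $\gamma$ and
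rationally independent edge lengths. Let the matrices $W_v$ be independent and
Haar distributed. For every smooth compactly supported real function $f$,
\[
\E_S\big|\Phi_S(f)-\Phi_m^{\rm CUE}(f)\big|
\le C_f\big(\Lambda\gamma^{-1/2}m^{-1/10}+m^{-1/12}\big),
\]
where the constant $C_f$ depends only on $f$.
\end{theorem}

\begin{proof}
Put $\epsilon=6\gamma^{-1/2}m^{-1/10}$. By Theorem \ref{thm:que}, there is a
vertex $u$ with $\E^\circ|X_u-1|\le\epsilon$. Let $Y=L/\Tr L$ and
$Y'=\Pi_u/m$, and let $D$ be as in Lemma \ref{lem:energy}.

We first replace $Y$ by $Y'$. Let $\bar\ell=\Tr L/N$, let $L_v$ be the block of
$L$ on $\Out(v)$, and put $\bar\ell_v=\Tr L_v/m$ and
$\xi_v=\psi_v/\|\psi_v\|$. Then
\[
N\langle\psi,Y\psi\rangle-1
=\frac1n\sum_vX_v\frac{\langle\xi_v,L_v\xi_v\rangle-\bar\ell_v}{\bar\ell}
+\frac1n\sum_v(X_v-1)\frac{\bar\ell_v}{\bar\ell}.
\]
Under $\Prob^v$ the vector $\xi_v$ is uniform on the sphere, so
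$\langle\xi_v,L_v\xi_v\rangle$ has mean $\bar\ell_v$ and variance at most
$(\Lambda\bar\ell)^2/m$. Moreover $N\langle\psi,Y'\psi\rangle=X_u$. Hence
\[
\E^\circ\big|N\langle\psi,(Y-Y')\psi\rangle\big|
\le\Lambda m^{-1/2}+(\Lambda+1)\epsilon .
\]
The matrix $DS$ has the law of $S$. Lemmas \ref{lem:energy} and
\ref{lem:compare} therefore give
\begin{equation}\label{eq:step1}
\E_S\Big|\Phi_S(f)-\E_D\exp\big(\ii\langle\Xi_{Y'}(DS),f\rangle\big)\Big|
\le\big(\Lambda m^{-1/2}+(\Lambda+1)\epsilon\big)\int|xf'(x)|\dd x .
\end{equation}

Next, let $Z\in\mathcal U_m$ be the diagonal matrix of the phases that $D$ puts
on the edges at $u$. We apply \eqref{eq:reduce} to $DS$. Its vertex matrix at
$u$ is $ZW_u$. The phases on the bonds entering $u$ only multiply the final
amplitudes of a scattering solution. So the matrix $\Theta_u$ of $DS$ has the
form $Z\Theta$, where $\Theta$ is a unitary matrix depending on neither $W_u$
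nor $Z$. Thus, almost surely,
\[
\exp\big(\ii\langle\Xi_{Y'}(DS),f\rangle\big)=F(ZW_uZ\Theta).
\]
Condition on the other vertex matrices and on the other phases, which fixes
$\Theta$. Theorem \ref{thm:twirl} and the triangle inequality give
\begin{equation}\label{eq:step2}
\E_S\Big|\E_D\exp\big(\ii\langle\Xi_{Y'}(DS),f\rangle\big)
-\Phi_m^{\rm CUE}(f)\Big|\le18m^{-1/2}+\|f'\|_{L^1}m^{-1/12}.
\end{equation}
Adding \eqref{eq:step1} and \eqref{eq:step2} completes the proof.
\end{proof}

\begin{corollary}\label{cor:sine}
Along any sequence of such quantum graphs with bounded $\Lambda$ and with
$\gamma\,m^{1/5}\to\infty$, the law of the unfolded spectrum seen from a
uniformly chosen high energy converges weakly, in probability, to the law of the
sine process.
\end{corollary}

\begin{proof}
Since $\gamma\le2$, we have $m\to\infty$. By Theorem \ref{thm:main}, $\Phi_S(f)$
converges in probability to the characteristic functional of the sine process,
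for each $f$. The law in question is that of $\Xi_Y(DS)$ with $S$ fixed. Its
intensity is the Lebesgue measure, by \eqref{eq:counting} and because
$e^{2\pi\ii xY}D$ has the law of $D$. These laws are therefore tight, and
$|\Phi_S(f)-\Phi_S(\tilde f)|\le\|f-\tilde f\|_{L^1}$. So a countable set of test
functions determines weak convergence. Every subsequence has a further
subsequence along which all of them converge almost surely, which proves the
claim.
\end{proof}

\begin{example}
The corollary applies to the complete graphs $K_{m+1}$, which are the setting of
\cite{KS,PW}, and to the complete bipartite graphs $K_{m,m}$. It applies to
non-bipartite and bipartite Ramanujan graphs of any size, as soon as their degree
tends to infinity. It also covers a ring of $n=o(m^{1/10})$ vertices in which
neighbors are joined by $m/2$ parallel edges; there $\gamma$ is of order
$n^{-2}$.
\end{example}

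\begin{remark}
Tanner \cite{Tanner} considers the eigenphases of $DS$, with an independent
phase on every bond. Theorem \ref{thm:main} holds for these ensembles too, with
$\Lambda=1$. Indeed, rational independence was used only in Lemma
\ref{lem:energy}, so we may take $Y=\I/N$ in the proof. The additional phases can
be absorbed into the $W_v$, and averaging over them does not increase the error.
\end{remark}

\section{Conclusions and future directions}

We have shown that a typical quantum graph on an expander of large degree has
the local spectral statistics of the Gaussian Unitary Ensemble. A character
expansion lets the energy average stand in for a Haar average
at one vertex, and equidistribution of eigenvectors transfers the statistics of
that vertex to the whole spectrum.

Three questions remain open. The first is the time reversal invariant case, in
which the $W_v$ are symmetric and the orthogonal class is expected. There the
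amplitudes at a vertex are confined to a real subspace, and \eqref{eq:entropy}
acquires a correction. The second is exact universality at fixed degree, where a
single vertex no longer provides enough levels. The third is the case of
prescribed couplings, such as Fourier matrices, for which one would need a
substitute for Lemma \ref{lem:vertex}. We have not tried to optimize the
exponents in Theorems \ref{thm:twirl} and \ref{thm:que}.

\appendix
\section{An anti-concentration estimate}\label{sec:app}

The following lemma was used in the proof of Lemma \ref{lem:influence}. It says
that multiple scattering at a Haar distributed vertex cannot avoid any fixed
direction.

\begin{lemma}\label{lem:anti}
Let $m\ge2$, let $C$ be an $m\times m$ contraction, and let $c\in\C^m$ be
non-zero. For Haar distributed $W\in\mathcal U_m$, let $x$ be the almost surely
unique solution of $x=W(c+Cx)$. Then, for every non-zero matrix $B$ with $m$
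columns,
\[
\E\frac{\|x\|}{\|Bx\|}\le\frac{8\sqrt m}{\|B\|_2}.
\]
\end{lemma}

\begin{proof}
Note that $x\ne0$. By diagonalizing $B^*B$ and using the convexity of
$t\mapsto t^{-1/2}$, it suffices to prove
$\E[\|x\|/|\langle q,x\rangle|]\le8\sqrt m$ for every unit vector $q$.

Let $q'$ be uniform on the unit sphere of $q^\perp$, and let $\mathcal P$ be the
plane spanned by $q$ and $q'$. Write $W=VW_0$, where $V$ is a Haar unitary of
$\mathcal P$, extended by the identity, and $W_0$ is Haar distributed and
independent of $(q',V)$. Then $W$ is Haar distributed and independent of $q'$,
so $x$ is independent of $q'$. Decompose $x=y+y^\perp$, with
$y\in\mathcal P$ and $y^\perp\perp\mathcal P$. In particular $y\ne0$ almost
surely.

The second and fourth moments of a uniform unit vector, together with H\"older's
inequality, give
$\E_{q'}|\langle q',x\rangle|\ge\|x-\langle q,x\rangle q\|/\sqrt{2m}$. By
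convexity of the norm, $\E_{q'}\|y\|\ge\|x\|/\sqrt{2m}$. Since
$\langle q,x\rangle=\langle q,y\rangle$, it is enough to show that
\begin{equation}\label{eq:two}
\E\frac{\|y\|}{|\langle q,y\rangle|}\le4 .
\end{equation}

Condition on $W_0$ and $q'$. The component of the equation for $x$ orthogonal to
$\mathcal P$ does not involve $V$. It almost surely determines $y^\perp$ as an
affine function of $y$, because the law of $W_0$ is invariant under
multiplication by a phase. The other component then reads
\[
y=V(c'+C'y),
\]
where the vector $c'\in\mathcal P$ and the operator $C'$ on $\mathcal P$ do not
depend on $V$. Almost surely $\I-VC'$ is invertible, and so $c'\ne0$. The operator
$C'$ is a contraction: it does not depend on $c$, and for $c=0$ and any
$y\in\mathcal P$, with the corresponding $y^\perp$,
\[
\|C'y\|^2+\|y^\perp\|^2=\|C(y+y^\perp)\|^2\le\|y\|^2+\|y^\perp\|^2 .
\]

On $2\times2$ matrices the adjugate is linear and preserves the operator norm.
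Hence $y$ is proportional to
\[
\adj(\I-VC')\,Vc'=Vc'-(\det V)\adj(C')\,c',
\]
a vector of norm at most $2\|c'\|$. Given $\det V$, the vector $Vc'$ is uniform
on the sphere of radius $\|c'\|$ in $\mathcal P$, so $\langle q,Vc'\rangle$ is
uniform on the disc of radius $\|c'\|$. For any $t_0\in\C$, the mean of
$1/|t-t_0|$ over this disc is at most $2/\|c'\|$. This proves \eqref{eq:two}.
\end{proof}

\end{document}
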